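\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumitem,geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newcommand{\eps}{\varepsilon}
\newcommand{\F}{\mathbb{F}}
\newcommand{\problem}[3]{\medskip\noindent\textbf{Problem:} \textsc{#1}\\
\textbf{Input:} #2\\ \textbf{Question:} #3\medskip}

\begin{document}

\title{Completeness Results for Shortest Resolution Refutations and their
Application to Optimal Branching}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
On an infeasible instance, a satisfiability or branch and bound (B\&B) solver can do no
better than the smallest proof that its rules can produce. Liberatore [\emph{Artificial
Intelligence} (2000); \emph{ACM Transactions on Computational Logic} (2006)] studied how
hard it is to compute the size of that proof and to choose a branching variable that
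attains it, and left wide gaps between the lower and upper bounds. In this article, we
first show that deciding whether a CNF formula has a resolution refutation of length at
most $k$, with $k$ written in binary, is NEXP-complete, for both general and regular
resolution. We then show that the same question for DPLL and B\&B trees is
PSPACE-complete, as is deciding whether a given variable is optimal to branch on. For
formulas with $N$ variables, approximating the optimal size within a factor of
$2^{N^{1-\eps}}$ is EXP-hard for resolution and PSPACE-hard for trees. The proofs resemble a
counting reduction of Anderson, Le Bodic and Morgan for an abstract model of branching,
but apply to refutations that may reuse their lemmas.
\end{abstract}

\section{Introduction}

Complete solvers for satisfiability and integer programming establish infeasibility by
search. The DPLL procedure \cite{DLL} and branch and bound (B\&B) build a tree of case
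distinctions, while clause learning builds a resolution refutation, in which a derived
clause may be used many times. The size of the smallest such object is the benchmark
against which any branching rule is measured. It is often exponential in the size of the
instance, so in questions about it the size bound is naturally written in binary.
Liberatore \cite{Lib00,Lib06} studied these questions and proved hardness for NP, for coNP
and for some classes slightly above them. To our knowledge, the following have remained
open:
\begin{itemize}[leftmargin=*]
\item What is the complexity of deciding whether a formula has a resolution refutation, or
a regular one, of length at most $k$?
\item What is the complexity of the same question for DPLL trees?
\item What is the complexity of deciding whether a given variable is optimal to branch on?
\end{itemize}

\noindent We answer all three. With $N$ the number of variables, our results are:
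\begin{itemize}[leftmargin=*]
\item The first problem is NEXP-complete, for general and for regular resolution
(Section~\ref{sec:dag}).
\item Approximating the length of a shortest refutation within $2^{N^{1-\eps}}$ is
EXP-hard. Hence no polynomial-time algorithm achieves this factor, without any complexity
assumption (Section~\ref{sec:dag}).
\item The second problem is PSPACE-complete, as is its analogue for B\&B trees of binary
programs. Both remain hard with a gap of $2^{N^{1-\eps}}$ (Section~\ref{sec:tree}).
\item The third problem is PSPACE-complete (Section~\ref{sec:var}).
\end{itemize}

Our reductions resemble the one by which Anderson, Le Bodic and Morgan \cite{ALM} prove
PP-hardness, under Turing reductions, in the abstract branching model of Le Bodic and
Nemhauser \cite{LN}. They force the top of the tree to \emph{list} an exponential family of
objects, and then \emph{charge} one more branching to exactly those objects that are to be
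counted. The optimal size reveals the count.

Our construction has two analogous stages. In the listing stage, we let the solver
choose part of each object, so that the optimal size reflects the value of a game rather
than a fixed count. In the charging stage, one more branching is not enough, since a
resolution refutation could pay for it once and reuse the result for every object. We
instead use a gadget that we call the \emph{toll}. The toll can be refuted in polynomial
length for any single object, but doing so requires a clause that nearly identifies that
object. This is the main new ingredient.

\subsection{State-of-the-art hardness results}

When $k$ is written in unary, deciding whether there is a resolution refutation of length
at most $k$ is NP-complete, by a result of Iwama \cite{Iwama}. Alekhnovich et al.\
\cite{ABMP} show that the minimum length is hard to approximate, and Atserias and M\"uller
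\cite{AM} show that it is NP-hard to distinguish polynomial length from length
$2^{N^{\Omega(1)}}$. For $k$ in binary, Liberatore \cite{Lib06} proves coNP-hardness for
DPLL and for regular resolution, and NP$^{\mathrm{PP}}$-hardness for DPLL subject to a
conjecture. He also shows that choosing an optimal branching literal is in PSPACE
\cite{Lib00} and is $\Delta_2^p[\log n]$-hard \cite{Lib06}.

For binary programs, Gl\"aser and Pfetsch \cite{GP} prove that computing the size of a
smallest B\&B tree with variable disjunctions is \#P-hard. They also prove NP-hardness of
approximation within $2^{(1/2-\eps)N}$, a larger factor than ours but for a smaller class.

\subsection{Related work}

Completeness results are known for other measures of refutations. Berkholz \cite{Berkholz}
shows that resolution width is EXP-complete. Chan \cite{Chan} shows that resolution depth
is PSPACE-complete, and Chan et al.\ \cite{CLNV} extend this to approximation within any
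additive constant. Our reductions give hardness of approximation within $N^{1-\eps}$ for
both measures. A separate line of work \cite{AR,dR,CdR} bounds the time needed to find
short tree-like proofs, under parameterized or exponential time hypotheses.

Several parts of our construction are borrowed. The registers, pointers and activity flags
of Section~\ref{sec:analysis}, and the way we argue about them, adapt the formulas of
Atserias and M\"uller \cite{AM} and their simplification by de Rezende et al.\
\cite{dRGNPRS}. The toll composes the formulas of Bonet and Galesi \cite{BG} with the
indexing gadget of Raz and McKenzie \cite{RM}, with the indices restricted to a
Reed--Solomon code. Relating proof length to a covering problem, and amplifying the gap by
composition, follows Alekhnovich et al.\ \cite{ABMP}. Our compatibility test for views is
that of Feige et al.\ \cite{FGLSS}.

\section{Liberatore's problems}\label{sec:problems}

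Throughout, logarithms are binary, hardness is under Karp reductions, and $0<\eps<1/2$ is
an arbitrary constant. A \emph{resolution refutation} of a CNF formula $\Phi$ is a sequence
of clauses ending in the empty clause, each of which belongs to $\Phi$ or is the resolvent
$A\vee B$ of earlier clauses $A\vee z$ and $B\vee\neg z$. Its \emph{length} is the number
of clauses, and its \emph{width} is the size of its largest clause. It is \emph{regular} if
no variable is resolved on twice along a path of the derivation. We write $L(\Phi)$ for the
minimum length. A \emph{backtracking tree} for $\Phi$ is a full binary tree whose internal
nodes branch on variables, such that the assignment at every leaf falsifies a clause.

All of our reductions pass through games. A \emph{game} $\Gamma$ has positions
$\{0,1\}^n$, a start position $s_0$, and a Boolean circuit of fan-in two with $g\ge n$
nodes, counting inputs. Given a position $s$, the circuit reports whether $s$ belongs to
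the \emph{solver}, belongs to the \emph{adversary}, or is \emph{terminal}, and it outputs
two successors $s^0$ and $s^1$. The owner of a position chooses the successor. A position
is \emph{dead} if it belongs to the adversary and is equal to both of its successors.

A set $T$ of terminal positions is \emph{forcible} from $s$ if the solver can make play
from $s$ end in $T$. Equivalently, $s$ lies in the smallest set that contains $T$, every
solver position with a successor in the set, and every adversary position with both
successors in the set. Let
\[
\kappa(\Gamma)=\min\{|T| : T \text{ is forcible from } s_0\},
\]
with $\kappa(\Gamma)=\infty$ if there is no such set. A \emph{winning strategy} is an
acyclic graph on a set of positions, rooted at $s_0$, in which each solver position has an
edge to one successor, each adversary position has edges to both, and the sinks are
terminal. Its \emph{depth} is the number of edges on a longest path. A winning strategy
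exists if and only if $\kappa(\Gamma)<\infty$, as one sees by ordering positions by the
stage at which they enter the smallest set above.

The following theorem turns a game into a formula. We prove it in
Section~\ref{sec:analysis}. The parameter $w$ controls the toll, and $w=0$ turns it off.

\begin{theorem}\label{thm:main}
Let $\Gamma$ be a game, let $W\ge256$ be a power of two, let $2\le D\le W$, and let $w$ be
an integer with $w=0$ or $w\ge6n$. In time polynomial in $g+W+w$, one can construct an
unsatisfiable CNF formula $\Phi$ with $N\ge W$ variables and the following properties.
\begin{enumerate}[label=(\alph*),leftmargin=*]
\item If $\Gamma$ has a winning strategy with $\sigma$ positions and depth $d$, then $\Phi$
has a refutation of length $\sigma\cdot(g+W+w)^{O(1)}$, which is regular if $d<D$.
\item If $w=0$, then $N=O(DW(g+\log W))$, and the refutation in (a) has width
$O(g+\log W)$. If also $d<D$, then $\Phi$ has a backtracking tree of depth
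$O(D(g+\log W))$.
\item If $L(\Phi)\le2^{W/50}$, then $\kappa(\Gamma)<\infty$. If in addition $L(\Phi)<2^w$,
then $\kappa(\Gamma)\le 2DW\cdot L(\Phi)$.
\end{enumerate}
\end{theorem}

\subsection{The Shortest Refutation problem}\label{sec:dag}

\problem{Shortest Refutation}{A CNF formula $\Phi$ and an integer $k$ in binary.}{Does
$\Phi$ have a resolution refutation of length at most $k$?}

\begin{theorem}\label{thm:nexp}
\textsc{Shortest Refutation} is NEXP-complete, and so is its variant for regular
refutations. Moreover, there is a constant $\delta>0$ such that, given an unsatisfiable
$\Phi$ and an integer $k$, it is NEXP-hard to distinguish between the following cases:
\begin{enumerate}[leftmargin=*]
\item $\Phi$ has a regular refutation of length at most $k$;
\item $L(\Phi)>2^{N^\delta}k$.
\end{enumerate}
\end{theorem}

\noindent We use the following form of the theorem $\mathrm{MIP}=\mathrm{NEXP}$
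\cite{BFL,FRS}.

\begin{lemma}[Babai, Fortnow and Lund, 1991]\label{lem:bfl}
Every language $\mathcal L\in\mathrm{NEXP}$ has a probabilistic polynomial-time oracle
verifier such that, if $x\in\mathcal L$, some oracle makes it accept $x$ with probability
$1$, and if $x\notin\mathcal L$, every oracle makes it accept $x$ with probability at most
$1/2$.
\end{lemma}

Fix $x$, and let $R\ge|x|$ be a polynomial bound on the running time of the verifier. We
may assume that $R$ exceeds any given constant. A \emph{view} is a pair
$(\rho,a)\in\{0,1\}^R\times\{0,1\}^R$. It describes the run with random bits $\rho$ in
which the $j$th query is answered by the $j$th bit of $a$. Two views are \emph{compatible}
if both runs accept and no query receives two different answers, within either run or
across the two.

\begin{lemma}\label{lem:views}
Let $x\notin\mathcal L$. Let $Z$ be a set of views such that, for all
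$\rho_0,\rho_1\in\{0,1\}^R$, there are compatible views $(\rho_0,a_0)$ and $(\rho_1,a_1)$
in $Z$. Then $|Z|\ge\frac32\cdot2^R$.
\end{lemma}

\begin{proof}
Every $\rho$ occurs in some view of $Z$. Let $U$ be the set of those that occur in exactly
one. The views belonging to members of $U$ are compatible with themselves and with each
other, so a single oracle agrees with all of them. With this oracle, the verifier accepts
on every $\rho\in U$. Hence $|U|\le2^{R-1}$, and
$|Z|\ge|U|+2(2^R-|U|)\ge\frac32\cdot2^R$.
\end{proof}

\paragraph{Proof of Theorem~\ref{thm:nexp}.}
An unsatisfiable formula has a regular refutation of length less than $2^{N+1}$, obtained
by branching on every variable. Both problems are therefore in NEXP, since we may guess and
check a refutation of length at most $\min(k,2^{N+1})$.

For hardness, let $\mathcal L\in\mathrm{NEXP}$, and define a game $\Gamma$ with $10R$
rounds. A position consists of a \emph{record}, which is a list of at most $10R$ views, and
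a \emph{scratch word} of at most $4R$ bits. Both are initially empty. Each round has $4R+1$
moves:
\begin{enumerate}[leftmargin=*]
\item The adversary writes $\rho_0$ and $\rho_1$ on the scratch word, one bit per move.
\item The solver writes $a_0$ and $a_1$, one bit per move.
\item If $(\rho_0,a_0)$ and $(\rho_1,a_1)$ are not compatible, the position is dead.
Otherwise, the adversary chooses one of the two views. It is appended to the record, and
the scratch word is erased.
\end{enumerate}
A position with $10R$ views in its record and an empty scratch word is terminal. Strings
that do not encode a position of this description are dead. We have $n=O(R^2)$ and
$g=R^{O(1)}$. Apply Theorem~\ref{thm:main} with
\[
D=10R(4R+1)+1,\qquad w=\max(6n,11R^2),
\]
and with $W$ the least power of two that is at least $550R^2$. Set $k=2^{10R^2+2R}$.

Suppose that $x\in\mathcal L$. The solver answers according to an oracle that always makes
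the verifier accept, setting unused answer bits to zero. This is a winning strategy of
depth $D-1$. Each of its positions is determined by the number of moves made and by the
random bits in the record and the scratch word, of which there are at most $(10R+1)R$.
Hence $\sigma\le D\cdot2^{10R^2+R}$. By Theorem~\ref{thm:main}(a), $\Phi$ has a regular
refutation of length $2^{10R^2+R}R^{O(1)}\le k$.

Suppose that $x\notin\mathcal L$. We claim that if $T$ is forcible from the start of a
round, with record $u$ and $j$ rounds remaining, then $T$ contains at least
$(\frac32\cdot2^R)^j$ records that extend $u$. This is clear for $j=0$. For $j>0$, let $Z$
be the set of views whose addition to $u$ gives a position from which $T$ is forcible. The
adversary chooses $\rho_0$, $\rho_1$ and the view to be appended, so $Z$ satisfies the
hypothesis of Lemma~\ref{lem:views}. Different members of $Z$ have disjoint sets of
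extensions, and the claim follows by induction. As $\log\frac32>\frac12$, we obtain
\[
\kappa(\Gamma)\ge\left(\tfrac32\cdot2^R\right)^{10R}>2^{10R^2+5R}.
\]
If $L(\Phi)\le2^{2R}k=2^{10R^2+4R}$, then $L(\Phi)<2^{11R^2}\le\min(2^w,2^{W/50})$.
Theorem~\ref{thm:main}(c) then gives $\kappa(\Gamma)\le2DW\cdot L(\Phi)\le2^{10R^2+5R}$,
which is a contradiction. Therefore $L(\Phi)>2^{2R}k$. Finally, $N\le R^c$ for an absolute
constant $c$, and we take $\delta=1/c$. \qed

\medskip
If we settle for EXP-hardness, the gap can be made almost as large as the trivial bound
$L(\Phi)<2^{N+1}$ allows.

\begin{theorem}\label{thm:exp}
It is EXP-hard to distinguish formulas that have a refutation of length at most
$2^{N^\eps}$ and width at most $N^\eps$ from unsatisfiable formulas with
$L(\Phi)>2^{N^{1-\eps}}$.
\end{theorem}

\begin{proof}
Every language in EXP is accepted by an alternating Turing machine in polynomial space
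\cite{CKS}, and we may assume that each non-halting configuration has two successors. Take
the configurations as positions. Existential ones belong to the solver, universal ones to
the adversary, accepting ones are terminal, and all other strings are dead. The input is
accepted if and only if $\kappa(\Gamma)<\infty$, and $g$ is polynomial in the input length.
By padding the circuit, we may assume that $g$ exceeds any given constant.

Apply Theorem~\ref{thm:main} with $w=0$, $D=2$, and $W$ the least power of two that is at
least $g^{3/\eps}$. Then $W\le N=O(W^{1+\eps/3})$. If the input is accepted, there is a
winning strategy with at most $2^n\le 2^g$ positions. This gives a refutation of length
$2^gW^{O(1)}\le2^{N^\eps}$ and width $O(g+\log W)\le N^\eps$. Otherwise,
$L(\Phi)>2^{W/50}\ge2^{N^{1-\eps}}$.
\end{proof}

\begin{corollary}
The following hold unconditionally.
\begin{enumerate}[leftmargin=*]
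\item \textsc{Shortest Refutation} belongs to neither NP nor coNP.
\item On unsatisfiable formulas, no polynomial-time algorithm approximates $L(\Phi)$ within
a factor of $2^{N^{1-\eps}}$, or the minimum width within a factor of $N^{1-\eps}$.
\end{enumerate}
\end{corollary}

\begin{proof}
Membership in NP would give $\mathrm{NEXP}=\mathrm{NP}$, contrary to the nondeterministic
time hierarchy theorem. Membership in coNP would give
$\mathrm{NP}\subseteq\mathrm{NEXP}\subseteq\mathrm{coNP}$, hence
$\mathrm{NP}=\mathrm{coNP}$ and the same contradiction. For the second statement, apply
Theorem~\ref{thm:exp} with $\eps/3$ and use $\mathrm P\ne\mathrm{EXP}$. For width, note
that there are at most $(2N+1)^\omega$ clauses of width at most $\omega$.
\end{proof}

\subsection{The Smallest Tree problem}\label{sec:tree}

A \emph{DPLL tree} is defined like a backtracking tree, except that at each leaf we only
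require unit propagation to reach a falsified clause. Let $t_B(\Phi)$ and $t_U(\Phi)$ be
the minimum numbers of leaves of a backtracking tree and of a DPLL tree. The former is also
the minimum number of leaves of a tree-like resolution refutation. Each propagation can be
replaced by a branching in which one child is a leaf, so
\begin{equation}\label{eq:trees}
t_U(\Phi)\le t_B(\Phi)\le(N+1)\,t_U(\Phi),\qquad L(\Phi)\le2\,t_B(\Phi).
\end{equation}
Adding the pure literal rule does not change $t_U$. Indeed, setting a pure literal yields a
formula that is both a restriction and a subformula of the original, and $t_U$ cannot
increase when we restrict a formula or add clauses to it. Below, $t$ stands for either
$t_B$ or $t_U$, and a \emph{tree} is of the corresponding kind.

\problem{Smallest Tree}{A CNF formula $\Phi$ and an integer $k$ in binary.}{Does $\Phi$
have a tree with at most $k$ leaves?}

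\begin{theorem}\label{thm:pspace}
\textsc{Smallest Tree} is PSPACE-complete. Moreover, it is PSPACE-hard to distinguish
formulas that have a backtracking tree of depth at most $N^\eps$ from unsatisfiable
formulas with $t_U(\Phi)>2^{N^{1-\eps}}$.
\end{theorem}

\begin{proof}
If the root may be a leaf, then $t(\Phi)=1$. Otherwise,
\begin{equation}\label{eq:rec}
t(\Phi)=\min_z\ \big(t(\Phi|_{z=0})+t(\Phi|_{z=1})\big),
\end{equation}
where the minimum over no variables is $\infty$. The recursion has depth at most $N$ and
its finite values are at most $2^N$, so it can be evaluated in polynomial space.

For hardness, take a prenex quantified Boolean formula with $\nu\ge1$ variables. In the
game $\Gamma$, the players assign the variables in order, the solver taking the existential
ones. A complete assignment is terminal if it satisfies the matrix, and is dead otherwise.
The formula is true if and only if there is a winning strategy, and such a strategy has
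depth $\nu$. As before, we may assume that $g>\nu$ and that $g$ is large.

Apply Theorem~\ref{thm:main} with $w=0$, $D=\nu+1$, and $W$ the least power of two that is
at least $g^{3/\eps}$. Then $W\le N=O(W^{1+2\eps/3})$. If the quantified formula is true,
then $\Phi$ has a backtracking tree of depth $O(W^{2\eps/3})\le N^\eps$. If it is false,
then $L(\Phi)>2^{W/50}$, and \eqref{eq:trees} gives
$t_U(\Phi)>2^{W/50}/(2N+2)\ge2^{N^{1-\eps}}$.
\end{proof}

\noindent In the second case, every backtracking tree has depth greater than $N^{1-\eps}$.
The same reduction therefore shows that resolution depth is PSPACE-hard to approximate
within $N^{1-\eps}$, for every $\eps$.

Now consider B\&B trees for binary programs, in which any variable may be branched on and a
leaf must have an LP relaxation that is infeasible or no better than the integer optimum.

\begin{corollary}\label{cor:bb}
Deciding whether a binary program has a B\&B tree with at most $k$ leaves is
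PSPACE-complete. Approximating the minimum within $2^{N^{1-\eps}}$ is PSPACE-hard.
\end{corollary}

\begin{proof}
The integer optimum and the recursion \eqref{eq:rec} can be computed in polynomial space.
For hardness, write each clause of an unsatisfiable formula as the constraint that its
literals sum to at least $1$. If unit propagation reaches a conflict at a node, then the LP
is infeasible, since each propagated value is forced. If it does not, then every clause not
yet satisfied has at least two unassigned literals, and setting the unassigned variables to
$\frac12$ gives a feasible point. The B\&B trees of this program are thus exactly the DPLL
trees of the formula, and Theorem~\ref{thm:pspace} applies, with $\eps/3$ in place of
$\eps$.
\end{proof}

\subsection{The Optimal Branching Variable problem}\label{sec:var}

Anderson, Le Bodic and Morgan \cite{ALM} show by example that, even in the abstract model,
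the best variable to branch on may be one whose gains are dominated by those of another.
For real formulas, we can say exactly how hard the best variable is to recognise.

\problem{Optimal Branching Variable}{A CNF formula $\Phi$ and a variable $z$.}{Does $\Phi$
have a tree with the minimum number of leaves whose root branches on $z$?}

\begin{theorem}\label{thm:var}
\textsc{Optimal Branching Variable} is PSPACE-complete for backtracking, DPLL and B\&B
trees.
\end{theorem}

\noindent Like Liberatore \cite{Lib00}, we compare two formulas by conjoining them.

\begin{lemma}\label{lem:disjoint}
Let $A$ and $B$ be unsatisfiable formulas with no common variable. Then
$t(A\wedge B)=\min(t(A),t(B))$. If $t(A)<t(B)$, then no smallest tree for $A\wedge B$
branches at the root on a variable of $B$.
\end{lemma}

\begin{proof}
A tree for $A$ or for $B$ is a tree for $A\wedge B$. For the converse, we use induction on
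the number of variables. If the root of a tree for $A\wedge B$ is a leaf, then $t(A)=1$ or
$t(B)=1$. If it branches on a variable $z$ of $B$, then by induction it has at least
\[
\min\big(t(A),t(B|_{z=0})\big)+\min\big(t(A),t(B|_{z=1})\big)\ge\min\big(t(A)+1,\,t(B)\big)
\]
leaves. The case of a variable of $A$ is symmetric. Both statements follow.
\end{proof}

\paragraph{Proof of Theorem~\ref{thm:var}.}
Membership follows from \eqref{eq:rec}. Let $A$ be the formula produced by
Theorem~\ref{thm:pspace} for $\eps=1/5$, and let $N$ be its number of variables. Let $B$ be
the pigeonhole formula with $h=\lceil N^{1/4}\rceil$ holes and $h+1$ pigeons, on fresh
variables. It has $h(h+1)$ variables, and $L(B)\ge2^{\Omega(h)}$ by Haken's theorem
\cite{Haken}. By \eqref{eq:trees}, for large $N$,
\[
2^{N^{1/5}}<t(B)\le2^{h(h+1)}<2^{N^{4/5}}.
\]
Fix a variable $z$ of $B$. Permuting pigeons and holes preserves $B$ and can map any
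variable to $z$, so some smallest tree for $B$ branches on $z$ at the root.

If the quantified formula is false, then $t(B)<t(A)$, and this tree is a smallest tree for
$A\wedge B$. If it is true, then $t(A)<t(B)$, and $z$ is not optimal by
Lemma~\ref{lem:disjoint}. Hardness follows since PSPACE is closed under complement. The
B\&B case follows from the proof of Corollary~\ref{cor:bb}. \qed

\section{Analysis of the register formula}\label{sec:analysis}

It remains to prove Theorem~\ref{thm:main}. Informally, the formula $\Phi$ claims that a
small pool of registers holds enough positions to answer every move of the solver, and that
an unsatisfiable toll holds at each terminal position among them. We use three known
results \cite{Urq,BG,AD}.

\begin{lemma}[Urquhart, 1987]\label{lem:urq}
In time polynomial in $h$, one can construct an unsatisfiable CNF formula $U_h$ with $O(h)$
variables such that $L(U_h)>2^h$.
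\end{lemma}

\begin{lemma}[Bonet and Galesi, 2001]\label{lem:bg}
In time polynomial in $w$, one can construct a 3-CNF formula $F_w$ that has a regular
refutation of length $w^{O(1)}$, but no refutation of width at most $w$.
\end{lemma}

\begin{lemma}[Atserias and Dalmau, 2008]\label{lem:ad}
Let $w\ge3$, and let $F$ be a 3-CNF formula with no refutation of width at most $w$. Then
there is a nonempty family $\mathcal H$ of partial assignments, closed under taking
subassignments, such that no member falsifies a clause of $F$, and any member that assigns
at most $w$ variables can be extended within $\mathcal H$ to any further variable.
\end{lemma}

\subsection{Registers and tolls}

If $w>0$, let $F=F_w$, and let $V$ be its set of variables. Choose a prime $q$ with
$|V|\le q\le2|V|$, and identify $V$ with a subset of $\F_q$. For a position $s$, let
$P_s\in\F_q[X]$ be the polynomial of degree less than $n$ whose coefficients are the bits
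of $s$. We enlarge the circuit of $\Gamma$ so that it also outputs $P_s(v)$, in binary, for
every $v\in V$. The enlarged circuit has size $(g+w)^{O(1)}$. If $w=0$, let $F$ consist of
the empty clause alone, let $V=\emptyset$, and leave the circuit unchanged.

There are $DW$ \emph{registers}, arranged in $D$ layers of $W$ each, with the layers
numbered modulo $D$. One register in layer $0$ is the \emph{root}. Each register $r$ has
its own copy of the following variables:
\begin{itemize}[leftmargin=*]
\item a \emph{flag}, which is true when $r$ is \emph{active};
\item a \emph{circuit variable} for each node of the circuit, where the input variables
give the position that $r$ \emph{holds};
\item a \emph{choice bit};
\item \emph{pointers} $0$ and $1$, each consisting of $\log W$ bits that address a register
of the next layer;
\item a \emph{toll variable} $y_{r,v,x}$ for each $v\in V$ and $x\in\F_q$.
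\end{itemize}
Pointer $b$ of $r$ is \emph{live} if the circuit variables of $r$ report a solver position,
or if they report an adversary position and the choice bit is $b$. The formula $\Phi_0$
expresses the following conditions.
\begin{enumerate}[label=(R\arabic*),start=0,leftmargin=*]
\item The root is active and holds $s_0$.
\item In an active register, the circuit variables respect every gate.
\item If $r$ is active, and its pointer $b$ is live and addresses $r'$, then $r'$ is active
and holds the successor $s^b$ reported by the circuit variables of $r$.
\item If $r$ is active and its circuit variables report a terminal position, then $F$ holds
when each $v$ is replaced by $y_{r,v,x}$, where $x$ is the value reported for $P_s(v)$.
\end{enumerate}

We use the direct encoding. Condition (R0) consists of unit clauses, and (R1) has one
clause for each incorrect combination of values at a gate. For each $r$, $b$ and $r'$, and
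each of the two ways of being live, (R2) has one clause for the flag of $r'$ and two for
each bit of its position. For each $r$, (R3) has one clause for each clause of $F$ and each
choice of the values $x$ for its at most three variables. Each clause of (R1)--(R3) written
for $r$ contains the negated flag of $r$ and at least one circuit variable of $r$.

Finally, let $\Phi=\Phi_0\wedge U_W$, with $U_W$ on fresh variables. This formula is
unsatisfiable, can be constructed in polynomial time, and has the number of variables
stated in Theorem~\ref{thm:main}.

For a position $s$, we call $y_{r,v,x}$ \emph{selected by $s$} if $x=P_s(v)$, and
\emph{unselected} otherwise. Distinct positions have distinct polynomials, so they select
fewer than $n$ common toll variables in any register.

\subsection{Building a refutation from a strategy}

A \emph{search graph} is a rooted acyclic graph in which every node carries a partial
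assignment, its \emph{memory}. The root has empty memory. An internal node with memory
$\alpha$ queries a variable $z$ that $\alpha$ does not assign, and the memory of its child
for the answer $b$ is contained in $\alpha\cup\{z=b\}$. The memory of every sink falsifies
a clause of the formula.

A search graph yields a refutation in the standard way. Working up from the sinks, we give
each node a clause falsified by its memory, which is either the clause of a child or the
resolvent of the clauses of both children. The length is at most the number of nodes, and
the width is at most the size of the largest memory. The refutation is regular if no path
queries a variable twice. Conversely, a regular refutation, read from the empty clause, is
a search graph with this last property.

\begin{lemma}\label{lem:upper}
Parts (a) and (b) of Theorem~\ref{thm:main} hold.
\end{lemma}

\begin{proof}
We build a search graph for $\Phi_0$. Whenever the memory falsifies a clause of (R0)--(R2),
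we stop at a sink. For a position $s$ of the strategy and a register $r$, let $[s,r]$ be a
node whose memory says only that $r$ is active and holds $s$. We first query the flag and
the position of the root, and arrive at $[s_0,\mathrm{root}]$.

From $[s,r]$, we query the remaining circuit variables of $r$ in topological order, keeping
all of the answers. By (R1), only the correct values avoid a sink. There are then two
cases.
\begin{itemize}[leftmargin=*]
\item \textbf{Case 1 ($s$ is not terminal):} If $s$ is a solver position, let $b$ be the
move of the strategy. Otherwise, query the choice bit and let $b$ be the answer. Query
pointer $b$, which is live, and let $r'$ be the register that it addresses. Since $D\ge2$,
we have $r'\ne r$. Query the flag and the position of $r'$. By (R2), only one sequence of
answers avoids a sink. After it, we forget the variables of $r$ and move to $[s^b,r']$.
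\item \textbf{Case 2 ($s$ is terminal):} Keeping the current memory, follow the search
graph of the regular refutation of $F$, with $y_{r,v,P_s(v)}$ in place of each variable
$v$. Every sink falsifies a clause of (R3). When $w=0$, the current memory already does so.
\end{itemize}

The graph is acyclic because the strategy is. There are at most $\sigma DW$ nodes $[s,r]$,
and each accounts for $(g+W+w)^{O(1)}$ further nodes. If $d<D$, then a path visits each
layer at most once, so it queries no variable twice. If $w=0$, then each memory, and each
passage from one node $[s,r]$ to the next or to a sink, involves $O(g+\log W)$ variables.
This bounds the width. It also bounds the depth of the backtracking tree obtained by
unfolding the graph when $d<D$.
\end{proof}

\subsection{Bounding the number of terminal positions}

Suppose that $L=L(\Phi)\le2^{W/50}$. The formulas $\Phi_0$ and $U_W$ share no variable, so
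every derived clause comes from only one of them. By Lemma~\ref{lem:urq}, a shortest
refutation $\Pi$ of $\Phi$ is therefore a refutation of $\Phi_0$. A clause \emph{mentions}
a register if it contains one of its variables.

\begin{lemma}\label{lem:restrict}
There is a partial assignment $\pi$ that assigns all flags and all variables of inactive
registers, and nothing else, such that:
\begin{enumerate}[leftmargin=*]
\item the root is active, and every layer has at least $W/4$ active registers;
\item every clause of $\Pi$ that $\pi$ does not satisfy mentions at most $W/16$ registers.
\end{enumerate}
\end{lemma}

\begin{proof}
Make the root active. Make each other register inactive independently with probability
$1/2$, and in that case assign its other variables uniformly at random. If a clause
mentions a register other than the root, then this register satisfies it with probability
at least $1/4$, independently of the others. A clause that mentions more than $W/16$
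registers is therefore not satisfied with probability at most $(3/4)^{W/16}\le2^{-W/40}$.
The second condition fails with probability at most $2^{W/50-W/40}=2^{-W/200}<1/2$. By
Hoeffding's inequality, the first fails with probability at most $De^{-W/8}<1/2$.
\end{proof}

When $w>0$, we say that a terminal position $s$ is \emph{named} by a clause $C$ at a
register $r$ if $C$ contains at least $w$ toll variables of $r$ that are selected by $s$,
and fewer than $w$ that are unselected. The next lemma is the reason why the toll cannot be
shared.

\begin{lemma}\label{lem:named}
If $w>0$, then the clauses of $\Pi$ name at most $2DWL$ positions in total.
\end{lemma}

\begin{proof}
Fix $C$ and $r$, and let $Y$ be the set of toll variables of $r$ in $C$. Suppose that $C$
names three positions at $r$. Then $|Y|\ge w\ge6n$. Each of the three selects more than
half of $Y$, and any two select fewer than $n$ common variables. By inclusion--exclusion,
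$|Y|>\frac32|Y|-3n$, so $|Y|<6n$, which is a contradiction. Each of the at most $DWL$ pairs
$(C,r)$ therefore names at most two positions.
\end{proof}

\begin{lemma}\label{lem:force}
The set of all terminal positions is forcible from $s_0$. If $L<2^w$, then so is the set of
terminal positions named by clauses of $\Pi$.
\end{lemma}

\begin{proof}
Let $T$ be the set in question, and call a position \emph{safe} if $T$ is not forcible from
it. Suppose for a contradiction that $s_0$ is safe. Both successors of a safe solver
position are safe, and so is at least one successor of a safe adversary position. A safe
terminal position lies outside $T$.

For the first statement, there are no safe terminal positions, and everything below that
concerns them is vacuous. For the second, we have $w>0$. Let $\mathcal H$ be given by
Lemma~\ref{lem:ad}. For each register $r$ and terminal position $s$, fix an assignment
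$\eta_{r,s}$ to the toll variables of $r$ that are unselected by $s$, such that
$\eta_{r,s}$ satisfies every clause of $\Pi$ containing at least $w$ of these variables. A
uniformly random assignment fails with probability at most $2^{-w}L<1$, so one exists.

\medskip\noindent\textbf{States.}
Fix $\pi$ from Lemma~\ref{lem:restrict}. A \emph{state} consists of a set of active
registers, called \emph{open}, and the following data for each open register $r$: a safe
position $p(r)$, values for the choice bit and the pointers, and, if $p(r)$ is terminal, an
assignment $h_r\in\mathcal H$. The position and the choice bit determine which pointers of
$r$ are live. A live pointer $b$ \emph{promises} the position $p(r)^b$ to the register that
it addresses, and the root is always promised $s_0$. We require that only active registers
receive promises, that all promised positions are safe, and that the promises made to a
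register agree with each other and, if it is open, with its position.

A state defines a partial assignment, which extends $\pi$ on the open registers as follows.
The circuit variables of $r$ take their values on input $p(r)$, and the choice bit and the
pointers are as given. If $p(r)$ is not terminal, all toll variables of $r$ are $0$. If it
is terminal, the unselected toll variables are set by $\eta_{r,p(r)}$, and
$y_{r,v,P_{p(r)}(v)}$ is set to $h_r(v)$ wherever the latter is defined.

This assignment falsifies no clause of $\Phi_0$. For (R0), this follows from the promise
made to the root. Consider a clause of (R1)--(R3) written for a register $r$. If $r$ is
inactive, the clause is satisfied by its flag. If $r$ is active but not open, the clause
has an unassigned circuit variable. If $r$ is open, then (R1) is satisfied, and (R2) is not
falsified because promises are kept. A clause of (R3) could be falsified only if $p(r)$
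were terminal and $h_r$ falsified a clause of $F$, which Lemma~\ref{lem:ad} excludes.

\medskip\noindent\textbf{Walking back through $\Pi$.}
A state \emph{fits} a clause $C$ if its assignment falsifies $C$, every open register is
mentioned by $C$, and each $h_r$ assigns only variables whose selected toll variable in $r$
occurs in $C$. The state with no open registers fits the empty clause. We show that if a
state fits a resolvent $C$ in $\Pi$, then some state fits one of its two premises.
Repeating this step leads to a falsified clause of $\Phi_0$, which is the desired
contradiction.

Since $C$ is falsified, $\pi$ does not satisfy it, so at most $W/16$ registers are open.
Let $r$ be an open register with $p(r)$ terminal. As $\eta_{r,p(r)}$ does not satisfy $C$,
the clause contains fewer than $w$ unselected toll variables of $r$. As $p(r)$ is safe, it
is not named, so $C$ also contains fewer than $w$ selected ones. Hence $h_r$ assigns fewer
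than $w$ variables.

Let $z$ be the variable resolved on, and let $r$ be its register. If $z$ is unassigned,
then $r$ is active, and we extend the state in up to two steps.
\begin{enumerate}[leftmargin=*]
\item If $r$ is not open, we open it. Let $p(r)$ be its promised position if it has one,
and $s_0$ otherwise. Set the choice bit so that every live pointer leads to a safe
successor. At most $3W/16+2$ registers are open, have received a promise, or equal $r$. The
next layer has at least $W/4\ge3W/16+4$ active registers, so we can direct the two pointers
to two distinct active registers that are none of these. If $p(r)$ is terminal, let $h_r$
be empty. All requirements on a state continue to hold.
\item If $z$ is still unassigned, then $p(r)$ is terminal and $z$ is a selected toll
variable $y_{r,v,x}$. Since $h_r$ assigns fewer than $w$ variables, we can extend it to $v$
within $\mathcal H$.
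\end{enumerate}

Now $z$ is assigned and $C$ is still falsified, so one premise $C'$ is falsified. Close
every register that $C'$ does not mention, withdrawing its promises. Restrict each
remaining $h_r$ to the variables whose selected toll variable occurs in $C'$. The result is
a state in which every variable of $C'$ has kept its value, so it fits $C'$.
\end{proof}

\paragraph{Proof of Theorem~\ref{thm:main}.}
Parts (a) and (b) are Lemma~\ref{lem:upper}. The first statement of (c) is the first
statement of Lemma~\ref{lem:force}. If $L(\Phi)<2^w$, then the named positions form a
forcible set by Lemma~\ref{lem:force}, and there are at most $2DW\cdot L(\Phi)$ of them by
Lemma~\ref{lem:named}. \qed

\section{Conclusions}

We have determined the complexity of three basic questions about optimal search. Deciding
whether a general or regular resolution refutation of a given length exists is
NEXP-complete. Deciding whether a DPLL or B\&B tree of a given size exists is
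PSPACE-complete, as is recognising an optimal branching variable. Unless
$\mathrm{EXP}=\mathrm{NEXP}$, the length of a shortest refutation therefore cannot be
computed even in exponential time, whereas the minimum width and the minimum tree size can.

Some questions remain. Our NEXP-hardness gap is $2^{N^\delta}$ for a small constant
$\delta$, and we do not know whether distinguishing length $k$ from length $k^2$ is still
NEXP-hard. Our formulas have clauses of logarithmic width, and we have not treated 3-CNF
formulas. It would also be interesting to find a toll for cutting planes, or to extend the
tree results to branching on general disjunctions.

\end{document}
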